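\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defin}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\title{\textbf{Period Doubling Universality for Smooth Maps\\ in Every Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Coullet and Tresser conjectured that period doubling is universal for dissipative systems of any dimension, finite or infinite. Exact rigidity is known to fail already in the plane. We prove parameter universality and rigidity outside a set of dimension zero for $\Cc^{2+\alpha}$ maps of a Banach space which are close to the one dimensional theory. The infinitely renormalizable maps form a $\Cc^1$ codimension one manifold, although renormalization is not differentiable. All their attractors are H\"older conjugate and have the same Hausdorff dimension. For H\'enon maps this answers a question of Avila and a question of de Carvalho, Lyubich and Martens.
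\end{abstract}

\section{Introduction}
Period doubling on the interval is universal in two senses \cite{Fe,CT}. The bifurcation parameters of a typical family converge at the rate $\delta=4.669\ldots$, and the limiting Cantor attractors all have the same small scale geometry. Coullet and Tresser conjectured that the same holds for dissipative systems of higher dimension, including infinite dimensional ones, see \cite{CT} and the introduction of \cite{LM}.

Collet, Eckmann and Koch \cite{CEK} proved the universality of $\delta$ for analytic maps of $\R^n$ close to one dimensional maps. The geometric half of the conjecture is false as stated. De Carvalho, Lyubich and Martens \cite{CLM} showed that the conjugacy between the one dimensional attractor and that of a H\'enon diffeomorphism is at best $1/2$-H\"older. Lyubich and Martens \cite{LM} then proved that, for analytic H\'enon-like maps of the plane, the conjugacy is smooth almost everywhere and the dimension of the invariant measure is universal. They suggested that this is the right form of the conjecture in all dimensions. The dimension of the attractor itself was left open. Avila asked whether it depends only on the average Jacobian \cite[Problem 6]{CLM}.

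Outside the analytic category there is a further obstacle: renormalization is not differentiable. On the interval this was overcome by Davie \cite{Da} and by de Faria, de Melo and Pinto \cite{dFdMP}. In the plane, Yang \cite{Ya} proved convergence of renormalization for sufficiently smooth maps which are assumed to have infinitely many regular returns, with no requirement that the Jacobian be close to zero. Nam \cite{Na} extended H\'enon renormalization to analytic maps in finite dimension.

Here we treat all dimensions at once. Let $E$ be any real Banach space, let $0<\alpha<1$ and let $g$ be the Feigenbaum function. We consider $\Cc^{2+\alpha}$ maps of a box in $\R\times E$ which are close to
$$F_*(x,y)=(g(x),0).$$
They need not be invertible. In Section \ref{sec:ren} we define a renormalization operator $R$ fixing $F_*$. A map is called \emph{infinitely renormalizable} if all its renormalizations stay in a fixed small neighborhood $D$ of $F_*$. The set of these maps is denoted by $W$. The next two statements are Theorem \ref{manifold} and Theorem \ref{param}.

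\paragraph{Theorem A.} $W$ is a $\Cc^1$ codimension one manifold in the space of $\Cc^{2+\alpha}$ maps. The renormalizations of its maps converge exponentially to $F_*$.

\paragraph{Theorem B.} A $\Cc^1$ family $F_t$ which crosses $W$ transversally at $t_\infty$ has period doubling parameters $t_n$ such that $\delta^n(t_n-t_\infty)$ converges to a non-zero limit. The same conclusion holds for every family close to $(x,y)\mapsto(1-tx^2,0)$.

\bigskip

The smoothness assumption cannot be lowered to $\Cc^2$, where hyperbolicity fails even on the interval \cite{CMMT}. An infinite dimensional example is the family $u\mapsto e^{\nu\Delta}(a-tu^2)$ on the continuous functions of a closed connected Riemannian manifold, where $a$ has mean one and $\nu$ is large. To see this, write $u=x+\varsigma y$ with $x$ constant, $y$ of mean zero and $\varsigma$ small.

Each $F\in W$ has a Cantor attractor $\Oo_F$, and there is a natural conjugacy $h:\Oo_*\to\Oo_F$ from the attractor of $g$. The following is Theorem \ref{geom}.

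\paragraph{Theorem C.} For every $F\in W$, both $h$ and $h^{-1}$ are H\"older. Outside a set of measure zero and Hausdorff dimension zero, $h$ is $\Cc^{1+\beta}$, $\beta>0$, with non-zero derivative. The Hausdorff and box dimensions of $\Oo_F$ are equal to the dimension $d=0.538\ldots$ of $\Oo_*$.

\bigskip

Theorem C is new also for the analytic H\'enon diffeomorphisms of \cite{CLM}, see Remark \ref{henon}. It answers Avila's question: the dimension does not even depend on the Jacobian. It also shows that the conjugacies between these attractors are always H\"older. This is \cite[Problem 4]{CLM}, where a negative answer was expected. Theorems A and C give, for the class $W$, the structure predicted by the Rigidity Conjecture of \cite{MPW}, with a single probabilistic rigidity class. Like those of \cite{CEK,CLM,LM}, our results are perturbative. We make no claim about maps with moderate dissipation.

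The method for Theorems A and B comes from Martens and Palmisano \cite{MP}. They replace differentiability by jump-out differentiability, and they find the invariant manifold by iterating almost horizontal curves. In their scheme the derivative may expand along the manifold, provided that it expands more across it. This is what allows us to reach $\Cc^{2+\alpha}$. Maps are controlled in $\Cc^{2+\alpha}$ and tangent vectors only in $\Cc^1$, where the unwanted growth rate is at most $2.6<\delta$. Their theorem is tailored to a degenerating operator, so we prove a version for a fixed point, using two-norm estimates in the manner of \cite{Da,KL}. The non-linear change of coordinates in $R$ is taken from \cite{CLM}. The good sets in Theorem C are a variant of the controlled points of \cite{LM}.

\paragraph{Standing notation.} The letter $C$ and the symbol $O(\cdot)$ stand for constants which may change from line to line. We write $r=2+\alpha$. The space $\R\times E$ carries the maximum norm.

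\section{Invariant manifolds at a fixed point}\label{sec:abs}
This section contains the general part of the argument. Fix Banach spaces $X_r\subset X_1\subset X_0$ with continuous inclusions and norms $\|\cdot\|_s$. Let $U$ be a neighborhood of $0$ in $X_r$ and let $R:U\to X_r$ satisfy $R0=0$.

\subsection{Jump-out differentiability and domination}
We use the following quantitative variant of the notion in \cite{MP}.

\begin{defin}
$R$ is \emph{jump-out differentiable} if for $v,v'\in U$ there are linear operators $L_{v,v'}:X_1\to X_1$ such that $Rv'-Rv=L_{v,v'}(v'-v)$ and
\begin{equation}\label{H1}
\begin{aligned}
\|L_{v,v'}u\|_0&\le C\|u\|_0,\\
\|(L_{v,v'}-L_{w,w'})u\|_0&\le C\left(\|v-w\|_1+\|v'-w'\|_1\right)\|u\|_1.
\end{aligned}
\end{equation}
We write $L=L_{0,0}$.
\end{defin}

\begin{defin}
Such an $R$ is \emph{hyperbolic with domination} if there are numbers $0<\theta_r<1<\theta_1<\delta$, a vector $e\in X_r$, a functional $\ell\in X_1^*$ with $\ell(e)=1$, and seminorms $[\cdot]_s$ with $[\cdot]_s+\|\cdot\|_0$ equivalent to $\|\cdot\|_s$, such that
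\begin{equation}\label{H2}
[Rv]_r\le\theta_r[v]_r+C\|v\|_0,\qquad [L_{v,v'}u]_1\le\theta_1[u]_1+C\|u\|_0,
\end{equation}
\begin{equation}\label{H3}
\|L^nu-\delta^n\ell(u)e\|_s\le C\theta_s^n\|u\|_s\quad\text{for }u\in X_s,\ s\in\{1,r\}.
\end{equation}
\end{defin}
In this case $Le=\delta e$ and $\ell L=\delta\ell$. Let $Qu=u-\ell(u)e$ and fix $\vartheta_r\in(\theta_r,1)$ and $\vartheta_1\in(\theta_1,\delta)$.

\begin{theo}[\bf Invariant Manifold Theorem]\label{IMT}
Let $R$ be hyperbolic with domination. There is an equivalent norm $|\cdot|_r$ on $X_r$ with the following property. For $\epsilon>0$ small enough let
$$D=\{v\in X_r:\ |\ell(v)|\le\epsilon,\ |Qv|_r<\epsilon\},\qquad W=\{v:\ R^nv\in D\text{ for all }n\ge0\}.$$
Then $W$ is the graph $\{z+\omega(z)e\}$ of a $\Cc^1$ function $\omega$ on the ball $|z|_r<\epsilon$ of $\ker\ell$. Moreover $|R^nv|_r\le\epsilon\vartheta_r^n$ for $v\in W$.
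\end{theo}
The proof takes the next three subsections.

\subsection{Cone field}
\begin{lem}\label{norms}
There are $\beta>0$ and equivalent norms $|\cdot|_s$ on $X_s$, $s\in\{1,r\}$, with $|u|_s=\max(|\ell(u)|,|Qu|_s)$, such that the following holds. Let $v,v'$ be small in $X_r$ and let $\kappa(v,v')=C(|v|_1+|v'|_1)^\beta$. Then
\begin{enumerate}
\item $|\ell(Rv)-\delta\ell(v)|\le\kappa(v,0)|v|_r$ and $|QRv|_r\le\vartheta_r|v|_r$,
\item $|\ell(L_{v,v'}u)-\delta\ell(u)|\le\kappa(v,v')|u|_1$ and $|QL_{v,v'}u|_1\le\vartheta_1|u|_1$,
\item $|\ell(u)|\le C\|u\|_0^\beta\|u\|_1^{1-\beta}$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $s$ and $\theta\in(\theta_s,\vartheta_s)$. For $z\in X_s\cap\ker\ell$ let $\|z\|_*=\sup_n\theta^{-n}\|L^nz\|_0$. Then $\|z\|_0\le\|z\|_*\le C\|z\|_s$ and $\|Lz\|_*\le\theta\|z\|_*$. Use $\|L^nu\|_0\le C^n\|u\|_0$ for $n$ up to a small multiple of $\log(\|u\|_s/\|u\|_0)$, and (\ref{H3}) from there on. This gives, for some $\beta>0$,
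\begin{equation}\label{interp}
|\ell(u)|+\|Qu\|_*\le C\|u\|_0^\beta\|u\|_s^{1-\beta},
\end{equation}
and in particular point 3.

If $s=1$ let $u'=L_{v,v'}u$. If $s=r$ let $v'=0$, $u=v$ and $u'=Rv$. In both cases
$$\|u'-Lu\|_0\le C(\|v\|_1+\|v'\|_1)\|u\|_s,\qquad\|u'-Lu\|_s\le C\|u\|_s.$$
Write $\kappa=\kappa(v,v')$. By (\ref{interp}) and (\ref{H2}),
\begin{align*}
\ell(u')&=\delta\ell(u)+O(\kappa\|u\|_s),\\
\|Qu'\|_*&\le\theta\|Qu\|_*+O(\kappa\|u\|_s),\\
[Qu']_s&\le\theta_s[Qu]_s+C\left(|\ell(u)|+\|Qu\|_*\right)+O(\kappa\|u\|_s).
\end{align*}
Define $|z|_s=\|z\|_*+\nu[z]_s$ on $\ker\ell$. Then
$$|Qu'|_s\le(\theta+C\nu)|Qu|_s+C\nu|\ell(u)|+O(\kappa\|u\|_s).$$
Choose first $\nu$ and then $v,v'$ small enough.
\end{proof}

Take $\epsilon$ so small that $\kappa\le\kappa_0$ on $D\times D$, where $\delta-\kappa_0>\vartheta_1$. Consider the cone
$$\mathcal K=\{u\in X_1:\ |Qu|_1\le|\ell(u)|\}.$$
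By point 2, the operators $L_{v,v'}$ with $v,v'\in D$ preserve $\mathcal K$ and expand $|\ell|$ on it by at least $\vartheta_1>1$. By point 1, $|QRv|_r<\epsilon$ for $v\in D$, and $\pm\ell(Rv)>\epsilon$ when $\pm\ell(v)=\epsilon$.

\subsection{Almost horizontal curves}
An \emph{almost horizontal curve} is a subset of $D$ which $\ell$ maps bijectively onto $[-\epsilon,\epsilon]$ and whose chords belong to $\mathcal K$.

\begin{lem}\label{curves}
Every almost horizontal curve meets $W$ in exactly one point. If $v\in W$ then $|R^nv|_r\le\epsilon\vartheta_r^n$ and $|\ell(v)|\le(1+\kappa_0)\epsilon/\delta<\epsilon$.
\end{lem}
\begin{proof}
Let $\gamma$ be almost horizontal. The function $\ell\circ R$ is continuous and injective along $\gamma$, and its image contains $[-\epsilon,\epsilon]$. The chords of $R\gamma$ are in $\mathcal K$. Hence $R\gamma\cap D$ is almost horizontal. It follows that the points of $\gamma$ which stay in $D$ for $n$ steps form a closed arc of $\ell$-length at most $2\epsilon\vartheta_1^{-n}$. These arcs are nested, so they have one common point.

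Suppose that $0\ne v\in W$ and $|Qv|_r\le|\ell(v)|$. By point 1 of Lemma \ref{norms} this inequality persists under $R$ and $|\ell|$ grows exponentially, which is impossible. Thus $|v|_r=|Qv|_r$ on $W$, and $|Rv|_r\le\vartheta_r|v|_r$. The last bound follows from point 1 and $|\ell(Rv)|\le\epsilon$.
\end{proof}
Applied to the segments parallel to $e$, the lemma defines the function $\omega$.

\subsection{Differentiability}
Let $v,v'\in W$, $L_n=L_{R^nv,R^nv'}$ and $\kappa_n=\kappa(R^nv,R^nv')\le C(\epsilon\vartheta_r^n)^\beta$. Define
\begin{equation}\label{elln}
\ell_n=\delta^{-n}\ell\circ L_{n-1}\cdots L_0\in X_1^*.
\end{equation}
By Lemma \ref{norms}, $L_n$ has norm at most $\delta+\kappa_n$ on $X_1$, and $\ell L_n-\delta\ell$ has norm at most $\kappa_n$. Hence $|\ell_{n+1}-\ell_n|\le C\kappa_n$. So $\ell_n$ converges uniformly to a functional $\ell_{v,v'}=\ell+O(\epsilon^\beta)$.

The map $R$ is Lipschitz for $|\cdot|_1$. By (\ref{H1}), the product in (\ref{elln}) therefore depends continuously on $(v,v')$ as an operator from $X_1$ to $X_0$, and it is bounded on $X_1$. By point 3 of Lemma \ref{norms}, $\ell_n$ is continuous in $(v,v')$ for $|\cdot|_1$. The same then holds for $\ell_{v,v'}$. Observe that
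$$\ell_{v,v'}(v'-v)=\lim_{n\to\infty}\delta^{-n}\ell(R^nv'-R^nv)=0.$$
For $v=z+\omega(z)e$ and $v'=z'+\omega(z')e$ this reads
$$\omega(z')-\omega(z)=-\frac{\ell_{v,v'}(z'-z)}{\ell_{v,v'}(e)}.$$
Thus $\omega$ is Lipschitz for $|\cdot|_1$, and then $\Cc^1$. The tangent space of $W$ at $v$ is the kernel of $\ell_v:=\ell_{v,v}$. This proves Theorem \ref{IMT}.

\subsection{Transversal curves}
\begin{prop}\label{incl}
Suppose that $\tau\mapsto\hat f_\tau$ is a $\Cc^2$ curve in $X_r$ through $\hat f_0=0$, with tangent $e$, and that $R\hat f_\tau=\hat f_{\delta\tau}$ for small $\tau$. Let $v_t$ be a curve in $D$ which is differentiable in $X_1$ at $t=0$, with $v_0\in W$ and $\ell_{v_0}(\dot v_0)=1$. Then there is $\tau_0>0$ such that
$$R^nv_{\tau\delta^{-n}}\to\hat f_\tau\quad\text{in }X_1,\text{ uniformly for }|\tau|\le\tau_0.$$
\end{prop}
\begin{proof}
It suffices to consider a sequence $\tau_n\to\tau$ with $|\tau_n|\le\tau_0$. Let $w_k=R^kv_0$, $w_k^n=R^kv_{\tau_n\delta^{-n}}$ and $\kappa_k=\kappa(w_k,w_k^n)$. For $\tau_0$ small, induction on $k\le n$ gives $w_k^n\in D$ and
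$$|w_k^n-w_k|_1\le2\delta^k|w_0^n-w_0|_1\le C\tau_0\delta^{k-n},\qquad\kappa_k\le C(\epsilon\vartheta_r^k+C\tau_0\delta^{k-n})^\beta.$$
Indeed, the second bound keeps $\prod_k(1+\kappa_k/\delta)$ below $2$, and the first one with Lemma \ref{curves} keeps $|\ell(w_k^n)|$ below $\epsilon$.

Let $\ell_k^n$ be defined as in (\ref{elln}) with the operators $L_{w_i,w_i^n}$. For fixed $j$ and $n\to\infty$, $\ell_j^n$ tends to the functional $\ell_j$ of the pair $(v_0,v_0)$. Moreover $|\ell^n_{n-m}-\ell^n_j|\le C(\vartheta_r^{\beta j}+\delta^{-\beta m})$. Since $\delta^n(w_0^n-w_0)\to\tau\dot v_0$ and $w_{n-m}\to0$, we obtain for each $m$
\begin{equation}\label{coord}
\limsup_{n\to\infty}\left|\delta^m\ell(w^n_{n-m})-\tau\right|\le C\delta^{-\beta m}.
\end{equation}

For large $n$ choose a small $\tau'_n$ with $\ell(\hat f_{\tau'_n})=\ell(w_n^n)$, and let $u_k=w_k^n-\hat f_{\tau'_n\delta^{k-n}}$. Because $\ell(u_n)=0$, no $u_k$ is a non-zero vector of $\mathcal K$. Hence $|u_{k+1}|_1=|Qu_{k+1}|_1\le\vartheta_1|u_k|_1$. For $M>m$ it follows that
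$$\limsup_{n\to\infty}|u_{n-m}|_1\le C\vartheta_1^{M-m}\delta^{-M}.$$
Letting $M\to\infty$ shows that $u_{n-m}\to0$ for each $m$. Now $\delta^m\ell(\hat f_{\tau'\delta^{-m}})=\tau'+O(\delta^{-m})$, so (\ref{coord}) gives $\tau'_n\to\tau$. Therefore $w_n^n\to\hat f_\tau$.
\end{proof}

\section{Renormalization of dissipative dynamics}\label{sec:ren}
We recall the one dimensional fixed point and then define the operator.

\subsection{The Feigenbaum function}
Let $Tf(x)=f(1)^{-1}f(f(f(1)x))$. Let $\mathcal H$ be the affine Banach space of even, real, bounded holomorphic functions on $\{|x^2-1|<2.5\}$ with $f(0)=1$.

\begin{theo}[\cite{La,EW}, see also \cite{Ly}]\label{lanford}
$T$ has a fixed point $g\in\mathcal H$, which is holomorphic on $|x|<\sqrt8$. The operator $T$ is smooth near $g$ and the following holds.
\begin{enumerate}
\item $DT_g$ has a simple eigenvalue $\delta=4.669\ldots$, with eigenvector $e$. The rest of its spectrum lies in an open disc of radius $\rho<1$.
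\item Parametrize the local unstable manifold by $f_\tau=g+\tau e+O(\tau^2)$ with $Tf_\tau=f_{\delta\tau}$. There is $\tau_*\ne0$ such that, for large $k$, $f_\tau$ has a cycle of period $2^k$ whose multiplier crosses $-1$ with non-zero speed at $\tau=\tau_*\delta^{-k}$.
\item An iterate under $T$ of the family $q_t(x)=1-tx^2$ crosses the local stable manifold transversally at the Feigenbaum parameter $t=1.401\ldots$.
\end{enumerate}
\end{theo}

Let $\lambda=g(1)=-0.3995\ldots$, $\sigma=|\lambda|$ and $I=[-1.01,1.01]$. We have $g'(1)=1/\lambda$ and
$$g(x)=1-1.52763x^2+0.10482x^4+0.02671x^6-0.00353x^8+\dots,$$
see \cite{La,BOT} for rigorous enclosures. Only rough consequences are needed. The function $g$ is concave on $I$, with $|g'|<2.6$ and $g(I)\subset[-0.43,1]$, and
\begin{equation}\label{rough}
g(\lambda I)\subset[0.75,1],\qquad 2\le|g'|\le1/\sigma\ \text{ on }[0.75,1],\qquad 1/\sigma>2.5.
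\end{equation}
Let $\psi_0(x)=g^{-1}(\lambda x)$, with the positive branch of $g^{-1}$, and $\psi_1(x)=\lambda x$. Then
$$[0.64,1.001]\subset\psi_0(I)\subset[0.63,1.002],\qquad0.15<\psi_0'<0.23.$$
The attractor $\Oo_*$ of $g$ is the limit set of the contractions $\psi_0,\psi_1$.

\subsection{Renormalization}
Let $B=I\times\{y\in E:|y|\le1\}$. Let $X_s$ be the Banach space of maps $B\to\R\times E$ with finite $\Cc^s$ norm $\|\cdot\|_s$. We write $u=(u_1,u_2)$ for their components, and
$$F=(\phi,\chi)=F_*+v,$$
with $v$ small in $X_r$. Such a map sends $B$ into itself.

Let $S(x,y)=(s(x),y/2+c)$, where $s$ is affine and close to $\lambda x$, and $c\in E$ is small. Define $\Psi:B\to B$ by
$$\Psi(x,y)=(\zeta(x,y),y/2+c),\qquad\phi\circ\Psi(x,y)=s(x),$$
where $\zeta$ is the solution close to $\psi_0(x)$. The map $\Psi$ is a $\Cc^r$ diffeomorphism onto its image. Let $\Gamma_i=F^{i-1}\circ\Psi$ for $i=1,2,3$, and
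\begin{equation}\label{RS}
R_SF=\Psi^{-1}\circ F^2\circ\Psi=S^{-1}\circ(\phi\circ\Gamma_3,\ \chi\circ\Gamma_2).
\end{equation}
To fix $S$ we use the normalization
$$Nu=\left(u_1(0,0),\ u_1(\sigma,0)-u_1(-\sigma,0),\ u_2(0,0)\right).$$
For a function $A$ of one variable let $\partial A=A\circ g-g'A$. At $F_*$, changing $s$ to $\lambda(x+A(x))$ and $c$ to $\dot c$ changes (\ref{RS}) by $-(\partial A,2\dot c)$ to first order. The first two entries of $N$ take the values $(1,-2g'(\sigma))$ on $\partial1$ and $(1,0)$ on $\partial x$. By the implicit function theorem there is a unique $S$ near $(\lambda x,y/2)$ with $N(R_SF-F_*)=0$.

\begin{defin}
With this choice of $S$, the \emph{renormalization} of $F$ is $RF=R_SF$.
\end{defin}
We identify $F$ with $v$ and write $Rv=RF-F_*$. Observe that $R(f,0)=(Tf,0)$ for $f\in\mathcal H$ near $g$.

\section{The manifold structure of the Feigenbaum class}
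In this section we check the hypotheses of Theorem \ref{IMT} and prove Theorems A and B.

\subsection{Hyperbolicity with domination}
For $s\in\{1,r\}$ consider the weights $w_{s,1}(x,y)=1+|g'(x)|^s$ and $w_{s,2}=1$. Define
$$[u]_1=\max_j\sup_p\frac{\|Du_j(p)\|}{w_{1,j}(p)},\qquad[u]_r=\max_j\sup_{p\ne q}\frac{\|D^2u_j(p)-D^2u_j(q)\|}{w_{r,j}(p)\,|p-q|^\alpha}.$$
The usual interpolation inequalities are proved on line segments, so they hold on $B$. In particular $[\cdot]_s+\|\cdot\|_0$ is equivalent to $\|\cdot\|_s$. The following proposition is proved in the Appendix.

\begin{prop}\label{LY}
Let $\theta_s>\sigma^{s-2}$ for $s\in\{1,r\}$. On a small ball of $X_r$ the operator $R$ is jump-out differentiable and satisfies (\ref{H2}). Moreover $[Lu]_s\le\theta_s[u]_s+C\|u\|_0$, and $L=P\mathcal T$, where
$$\mathcal Tu=\left(\frac{u_1(g(\lambda x),0)+g'(g(\lambda x))\,u_1(\lambda x,0)}{\lambda},\ 2u_2(\lambda x,0)\right)$$
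and $P$ is the projection onto $\ker N$ along $\{(\partial A,c):A\text{ affine},\ c\in E\}$.
\end{prop}

Fix $\theta_1=2.6$ and $\theta_r<1$ larger than $\sigma^\alpha$, $\rho$ and $2\sigma$. Identify $e$ with $(e(x),0)$.

\begin{prop}\label{spec}
There is $\ell\in X_1^*$ such that (\ref{H3}) holds.
\end{prop}
\begin{proof}
The second component of $L^nu$ is $2^n(u_2(\lambda^nx,0)-u_2(0,0))$. Its norm in $X_s$ is at most $C(2\sigma)^n\|u\|_s$. The first component of $Lu$ depends only on $x$ and on $u_1(\cdot,0)$. So it remains to study $L$ on $\Cc^s(I)$.

Let $\mathcal D$ be the set of functions $\partial A+p$, with $A$ and $p$ even polynomials. It is dense in $\Cc^3(I)$, because the odd part of $\partial A$ is $-g'A$, and every odd polynomial is $g'$ times an even analytic function. The equation $Tg=g$ gives $\mathcal T\partial A=\partial(\lambda^{-1}A(\lambda\,\cdot))$. Hence $L^n=P\mathcal T^n$ and $L^n\partial A=O(\sigma^n)$. The function $Pp=p-p(0)\,\partial x$ is tangent to $\mathcal H$, and on such functions $L=DT_g$. By Theorem \ref{lanford}, every $u\in\mathcal D$ satisfies
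\begin{equation}\label{dense}
L^nu=a(u)\delta^ne+O(\rho^n+\sigma^n)\quad\text{in }\Cc^3(I)
\end{equation}
for some number $a(u)$.

The inclusion $\Cc^s(I)\subset\Cc^0(I)$ is compact. By Proposition \ref{LY} and Hennion's theorem \cite{He}, the essential spectral radius of $L$ on $\Cc^s(I)$ is at most $\sigma^{s-2}$. Choose $\theta<\theta_s$ larger than $\sigma^{s-2}$, $\rho$ and $\sigma$, with no spectrum on the circle of radius $\theta$. Let $\Pi$ be the spectral projection for the outside of this circle. Iterating the inequality of Proposition \ref{LY} gives $\|L^nu\|_s\le C\theta^n\|u\|_s+C_n\|u\|_0$. On the range of $\Pi$ we have $\|L^{-n}\|=o(\theta^{-n})$, so
$$\|\Pi u\|_s\le o(1)\|u\|_s+C_n\|u\|_0\quad\text{as }n\to\infty.$$
Thus $\Pi$ is continuous along sequences which are bounded in $\Cc^s$ and converge uniformly. Every $u\in\Cc^s(I)$ is the limit of such a sequence from $\mathcal D$. By (\ref{dense}), $\Pi(\mathcal D)\subset\R e$. Therefore $\Pi u=\ell(u)e$, which gives (\ref{H3}). The functional is the same for both values of $s$, since $\ell(u)e=\lim\delta^{-n}L^nu$.
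\end{proof}

Propositions \ref{LY} and \ref{spec} allow us to apply Theorem \ref{IMT}. We take $D$ and $W$ from there.

\begin{theo}\label{manifold}
$W$ is a $\Cc^1$ codimension one manifold in $X_r$. For $F\in W$ we have $\|R^nF-F_*\|_r\le C\epsilon\vartheta_r^n$.
\end{theo}

\subsection{Parameter universality}
\begin{theo}\label{param}
Let $F_t$ be a curve in $D$ which is $\Cc^1$ in $X_1$, with $F_{t_\infty}\in W$ and $1/c:=\ell_{F_{t_\infty}}(\dot F_{t_\infty})\ne0$. Then
$$R^nF_{t_\infty+c\tau\delta^{-n}}\to(f_\tau,0)$$
in $\Cc^2$, uniformly for small $\tau$. For large $n$ there are parameters $t_n$ at which $F_t$ has a cycle of period $2^n$ with eigenvalue $-1$, and $\delta^n(t_n-t_\infty)\to c\tau_*$.

Such parameters, with $\delta^n(t_n-t_\infty)$ converging to a non-zero limit, also exist for every $\Cc^1$ curve in $X_r$ which is sufficiently $\Cc^1$-close to $(q_t,0)$, $t\in[1.3,1.5]$.
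\end{theo}
\begin{proof}
Proposition \ref{incl} gives the convergence in $\Cc^1$. The maps are bounded in $X_r$, so they converge in $\Cc^2$.

Fix $k$ large and consider the cycle of point 2 of Theorem \ref{lanford}, for $\tau$ near $\tau_*\delta^{-k}$. A map which is $\Cc^1$-close to $(f_\tau,0)$ has a nearby cycle. This cycle has a simple eigenvalue close to the multiplier, and the rest of its spectrum is close to $0$. By the intermediate value theorem, for $R^nF_{t_\infty+c\tau\delta^{-n}}$ this eigenvalue equals $-1$ at some $\tau=\tau_n\to\tau_*\delta^{-k}$. The corresponding cycle of $F_t$ has period $2^{n+k}$ and the same eigenvalue. Let $t_{n+k}=t_\infty+c\tau_n\delta^{-n}$.

For the last statement, use point 3 of Theorem \ref{lanford} and the classical inclination lemma in $\mathcal H$. For $j$ large and $t$ in a suitable compact interval, $(T^jq_t,0)$ is an arc in the interior of $D$. Its tangents lie in the interior of $\mathcal K$, and $\ell$ runs over $[-\epsilon/2,\epsilon/2]$ along it.

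Let $s_t$ be the scaling with $T^jq_t=s_t^{-1}q_t^{2^j}s_t$. The branch of $q_t^{2^j-1}$ through the critical value can be inverted on a neighborhood of $s_t(I)$. Indeed, its inverse is a composition of the analogues of $\psi_0$ for the maps $T^iq_t$. All but boundedly many of these maps are close to $g$ and their branches contract $I$ towards $1$, where the remaining branches are defined.

For $F_t$ close to $(q_t,0)$ define $\Psi_t=(\zeta_t,y/2)$ by requiring the first coordinate of $F_t^{2^j-1}\circ\Psi_t$ to be $s_t(x)$. Let $G_t=\Psi_t^{-1}F_t^{2^j}\Psi_t$. Since $q_t$ is analytic, $G_t$ is close to $(T^jq_t,0)$ in $X_r$. It is also $\Cc^1$-close to it as a curve in $X_1$. By Lemma \ref{curves}, $|\ell|<\epsilon/4$ on $W$, so $G_t$ meets $W$. At the intersection $\ell_{G_t}(\dot G_t)\ne0$, because $\dot G_t\in\mathcal K$ and $\ell_{G_t}$ is close to $\ell$. Apply the first part to $G_t$.
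\end{proof}

\section{Rigidity}
Fix $F\in W$. Let $F_n=R^nF$ and $\theta=\vartheta_r>2\sigma$. Let $\Psi_{n,0}$ be the change of coordinates of $F_n$, let $s_n$ be its scaling, and let $\Psi_{n,1}=F_n\circ\Psi_{n,0}$.

\subsection{The attractor}
\begin{lem}\label{shape}
The maps $\Psi_{n,0}$ and $\Psi_{n,1}$ are bounded in $\Cc^2$. They are $O(\theta^n)$-close to $(\psi_0(x),y/2)$ and $(\psi_1(x),0)$, and they contract by at least $0.51$. The first coordinate of $\Psi_{n,1}$ is $s_n(x)$. With $b_n=(C\epsilon)^{2^n}$,
$$D\Psi_{n,0}=\begin{pmatrix}\psi_0'+O(\theta^n)&O(b_n)\\0&1/2\end{pmatrix},\qquad D\Psi_{n,1}=\begin{pmatrix}\psi_1'+O(\theta^n)&0\\O(\theta^n)&O(b_n)\end{pmatrix}.$$
All error terms are small when $\epsilon$ is small.
\end{lem}
\begin{proof}
Everything except the bound $b_n$ follows from Theorem \ref{manifold}. Let $b=\sup\|D_yF\|$. Differentiating $\phi\circ\Psi=s(x)$ gives $D_y\zeta=O(b)$. Hence $D_y\Gamma_2=(0,O(b))$. Since this vector is vertical, $D_y\Gamma_3=O(b^2)$. By (\ref{RS}), $\|D_yRF\|\le Cb^2$. Now iterate.
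\end{proof}

For a word $u\in\{0,1\}^n$ let $\Psi_u=\Psi_{0,u_0}\circ\dots\circ\Psi_{n-1,u_{n-1}}$ and $\psi_u=\psi_{u_0}\circ\dots\circ\psi_{u_{n-1}}$. By induction $\Psi_u=F^{[u]}\circ\Psi_{0^n}$, where $[u]=\sum u_j2^j$. The first coordinate of $\Psi_{1^n}$ depends only on $x$. Writing $\pi$ for the projection on $\R$, we get
\begin{equation}\label{key}
\pi\circ F^{2^n-1-[u]}\circ\Psi_u(x,y)=s_0\circ\dots\circ s_{n-1}(x).
\end{equation}
This identity will substitute for the invertibility of $F$.

For $w\in\{0,1\}^{\mathbb N}$ let
$$p_n(w)=\lim_{m\to\infty}\Psi_{n,w_n}\circ\dots\circ\Psi_{m,w_m}(0),\qquad x_n(w)=\lim_{m\to\infty}\psi_{w_n}\circ\dots\circ\psi_{w_m}(0).$$
Then $p_n(w)=(x_n(w),0)+O(\theta^n)$. By (\ref{key}), $\Psi_{u0}(B)$ and $\Psi_{u1}(B)$ are disjoint. So $\Oo_F=\{p_0(w)\}$ is a Cantor set, and $F$ acts on it as the adding machine $w\mapsto w+1$. Its invariant measure is the uniform Bernoulli measure. The conjugacy is $h(x_0(w))=p_0(w)$.

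The next lemma justifies the word attractor. For plane maps it goes back to \cite{GST}.

\begin{lem}
Every orbit converges to $\Oo_F$ or to a cycle whose period is a power of $2$.
\end{lem}
\begin{proof}
After one step an orbit lies in $[-0.43,1.001]\times\{|y|\le1/4\}$. Since $g([-0.43,0.41])\subset[0.72,1]$, it either enters $\Psi_{0,0}(B)$ or stays over $[0.4,0.65]$. Over this interval $g'<-1.1$, and $F$ has a fixed point there. Suppose that the orbit stays, and let $(\xi,\eta)$ be its difference with the fixed point. If $|\xi|>|\eta|$ at some time, then this persists and $|\xi|$ grows exponentially, which is impossible. So $|\xi|\le|\eta|$ at all times, and $\eta$ is contracted. Apply this alternative successively to all $F_n$.
\end{proof}

Let $\varrho_n(w)\in[0,\infty]$ be the number of consecutive zeros in $w$ starting at $w_n$. Define the compact sets
$$Y_K=\{x_0(w):\ \varrho_n(w)\le n^2+K\text{ for all }n\ge0\},\qquad\mathcal E=\Oo_*\setminus\bigcup_KY_K.$$
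Let $d$ be the Hausdorff dimension of $\Oo_*$, see \cite{BOT2} for its value. We are ready to state the main theorem of this section.

\begin{theo}\label{geom}
There is $\beta>0$ such that for every $F\in W$ the following holds.
\begin{enumerate}
\item $h$ and $h^{-1}$ are H\"older.
\item $\mathcal E$ and $h(\mathcal E)$ have measure zero and Hausdorff dimension zero.
\item For each $x\in Y_K$ there is a vector $Dh(x)\ne0$ such that
$$|h(x')-h(x)-Dh(x)(x'-x)|\le C_K|x'-x|^{1+\beta}\quad\text{for all }x'\in\Oo_*.$$
The function $Dh$ is $\beta$-H\"older on $Y_K$.
\item $\Oo_F$ has Hausdorff and box dimension $d$. Its $d$-dimensional Hausdorff measure is positive and finite.
\end{enumerate}
\end{theo}

\subsection{Proof of points 1 and 2}
Let $w,w'$ first differ at the index $N$. For $n\le N$ write
$$\Delta_n=p_n(w')-p_n(w)=(\xi_n,\eta_n).$$
For $n<N$ we have $\Delta_n=M_n\Delta_{n+1}$, where $M_n$ is the mean of $D\Psi_{n,w_n}$ over the segment from $p_{n+1}(w)$ to $p_{n+1}(w')$. Hence $|\Delta_n|\le C\,0.51^{N-n}$. Moreover
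$$|\xi_N|\ge0.2,\qquad|\xi_n|\ge0.14|\xi_{n+1}|-Cb_n.$$
There is a constant $A$ such that $Cb_n\le10^{-N-2}$ whenever $2^n\ge A(N+1)$. Let $k$ be the first such $n$, or $k=N$ if that is smaller. Downward induction gives $|\xi_n|\ge10^{-(N-n)-1}$ for $k\le n\le N$.

The map $F$ is $3$-Lipschitz and $|s_n'|\ge1/3$. Applying (\ref{key}) to $u=w_0\dots w_{k-1}$ gives
$$3^{2^k}|\Delta_0|\ge3^{-k}|\xi_k|.$$
Since $2^k\le2A(N+1)$, we conclude that
$$C^{-N-1}\le|\Delta_0|\le C\,0.51^N.$$
The same bounds hold for $|x_0(w')-x_0(w)|$. This proves point 1.

If $x_0(w)\in\mathcal E$, then $\varrho_n(w)\ge n^2$ for infinitely many $n$. For a given $n$, the sequences with this property form $2^n$ cylinders of length $n+n^2$. Their total measure is $2^{-n^2}$, and their images in $\Oo_*$ and in $\Oo_F$ have diameter at most $C\,0.51^{n^2}$. The series $\sum_n2^n\,0.51^{an^2}$ converges for every $a>0$. This proves point 2.

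\subsection{Proof of point 3}
Let $x_0(w)\in Y_K$ and let $w'$ be arbitrary, with $N$ as above. Let $\xi_n^*=x_n(w')-x_n(w)$ and
$$V_n=\frac{\Delta_n}{\xi_n^*},\qquad a_n=\frac{\xi_n^*}{\xi_{n+1}^*},\qquad T_n=\frac{M_n}{a_n}.$$
Then $V_n=T_nV_{n+1}$ and $V_N=(1,0)+O(\theta^N)$. The number $a_n$ is the mean of $\psi'_{w_n}$ between $x_{n+1}(w)$ and $x_{n+1}(w')$. At level $n$ use the norm
$$\langle(\xi,\eta)\rangle_n=\max\left(|\xi|,\ 4^{-\varrho_n(w)}|\eta|\right).$$
Define $T_n^0(\xi,\eta)=(\xi,\eta/2a_n)$ if $w_n=0$, and $T_n^0(\xi,\eta)=(\xi,0)$ if $w_n=1$. In the first case $\varrho_n=\varrho_{n+1}+1$ and $1/(2a_n)<4$. So in both cases $T_n^0$ has norm at most $1$ from level $n+1$ to level $n$, and it fixes $(1,0)$. By Lemma \ref{shape}, in the same norms
$$\|T_n-T_n^0\|\le C\theta^n+Cb_n4^{(n+1)^2+K}\le C_K\theta^n.$$
Therefore all products $T_n\cdots T_m$ are bounded by $C_K$, and $\langle V_m-(1,0)\rangle_m\le C_K\theta^m$. For every $m\le N$ we obtain
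\begin{equation}\label{chord}
|V_0-T_0\cdots T_{m-1}(1,0)|\le C_K\theta^m.
\end{equation}

The operators $\hat T_n=D\Psi_{n,w_n}(p_{n+1}(w))/\psi'_{w_n}(x_{n+1}(w))$ satisfy the same estimates. Hence the limits
$$\hat V_n=\lim_{m\to\infty}\hat T_n\cdots\hat T_{m-1}(1,0)$$
exist, $\langle\hat V_n-(1,0)\rangle_n\le C_K\theta^n$, and (\ref{chord}) holds for $\hat V_0$ and the $\hat T_n$. In the ordinary norm, $T_n$ and $\hat T_n$ are bounded independently of $K$, and $\|T_n-\hat T_n\|\le C\,0.51^{N-n}$. Thus
$$|V_0-\hat V_0|\le C_K\theta^m+C^m\,0.51^{N-m}.$$
Take $m=\lfloor\nu N\rfloor$ with $\nu>0$ small. The right side is then exponentially small in $N$, at a rate independent of $K$ and $F$. Since $|\xi_0^*|\ge0.2\cdot0.15^N$, it is at most $C_K|\xi_0^*|^\beta$ for some $\beta>0$. This is the required estimate, with $Dh(x_0(w))=\hat V_0$. If both points belong to $Y_K$, exchanging their roles shows that $Dh$ is $\beta$-H\"older.

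It remains to show that $\hat V_0\ne0$. For $n$ large the first coordinate of $\hat V_n$ is close to $1$. The vector $\hat V_0$ is a non-zero multiple of $D\Psi_u\hat V_n$, where $u=w_0\dots w_{n-1}$. Differentiating (\ref{key}) shows that this is not zero.

\subsection{Proof of point 4}
The contractions $\psi_0,\psi_1$ are smooth and have disjoint images. Hence $\Oo_*$ has positive and finite $d$-dimensional measure, the maps $\psi_u$ have bounded distortion, and
\begin{equation}\label{bowen}
\sum_{|u|=n}|\psi_u(I)|^d\le C,
\end{equation}
see \cite[Chapters 4 and 5]{Fa}. By point 2 some $Y_K$ has positive $d$-dimensional measure. By points 1 and 3, $h$ is bi-Lipschitz on $Y_K$. So $\Oo_F$ has positive $d$-dimensional measure.

For the upper bound fix $N$ and a word $u$ of length $N$. Let $u[n,m)=u_n\dots u_{m-1}$. Let $\xi_n(u)$ and $\eta_n(u)$ be the horizontal and vertical diameters of $\Psi_{n,u_n}\circ\dots\circ\Psi_{N-1,u_{N-1}}(B)$. They depend only on $u[n,N)$.

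Along a chord at level $j+1$, the upper left entry of $D\Psi_{j,u_j}$ equals $\psi'_{u_j}(\psi_{u[j+1,N)}(0))$ up to a factor $1+O(\theta^j+0.51^{N-j})$. These errors are summable in $j$. Lemma \ref{shape} and bounded distortion therefore give
\begin{align*}
\xi_n(u)&\le C|\psi_{u[n,N)}(I)|+C\sum_{m=n}^{N-1}|\psi_{u[n,m)}(I)|\,b_m\,\eta_{m+1}(u),\\
\eta_n(u)&\le\begin{cases}\eta_{n+1}(u)/2&\text{if }u_n=0,\\ \xi_{n+1}(u)+Cb_n\eta_{n+1}(u)&\text{if }u_n=1.\end{cases}
\end{align*}
Let $\Xi_n$ and $H_n$ be the sums of $\xi_n(u)^d$ and $\eta_n(u)^d$ over all words $u[n,N)$. Since $d<1$, the $d$-th power is subadditive. By (\ref{bowen}),
$$\Xi_n\le C+C\sum_{m=n}^{N-1}b_m^dH_{m+1},\qquad H_n\le(2^{-d}+Cb_n^d)H_{n+1}+\Xi_{n+1}.$$
For $\epsilon$ small, the second inequality gives $\max H_n\le C(1+\max\Xi_n)$. Because $\sum b_m^d$ is small, the first one then bounds $\max\Xi_n$ independently of $N$. Thus
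$$\sum_{|u|=N}\left(\operatorname{diam}\Psi_u(B)\right)^d\le C,$$
and the $d$-dimensional measure of $\Oo_F$ is finite.

Let $d'>d$. The diameters decay exponentially, so $\sum_u(\operatorname{diam}\Psi_u(B))^{d'}$ converges when $u$ runs over all finite words. Hence at most $C\varsigma^{-d'}$ pieces have diameter at least $\varsigma$. Those of their children which have diameter less than $\varsigma$ cover $\Oo_F$. So the upper box dimension is at most $d'$. This concludes the proof of Theorem \ref{geom}.

\begin{rem}\label{henon}
The proof of Theorem \ref{geom} uses only Lemma \ref{shape}, the identity (\ref{key}) and a Lipschitz bound for $F$. It is unchanged if the entry $1/2$ is replaced by numbers of modulus at most $1/2$ and the vertical side of the box depends on $n$. This covers the strongly dissipative infinitely renormalizable H\'enon-like diffeomorphisms of \cite{CLM}.

Indeed, their renormalization is (\ref{RS}) with $S(x,y)=(s(x),s(y))$. By \cite[Theorem 4.1]{CLM}, after an affine change of coordinates, the renormalizations converge exponentially to $(g(x),x)$ in an analytic norm, and their $y$-derivatives are $O(\bar\epsilon^{2^n})$ for a small $\bar\epsilon$. Take $\theta\in(2\sigma,1)$ larger than the rate of convergence, and multiply the $y$-coordinate at level $n$ by $\theta^n$. Then Lemma \ref{shape} holds, in the form just described, from some level on. Theorem \ref{geom} follows for a deep renormalization. It then follows for the map itself, whose attractor is a finite disjoint union of diffeomorphic copies of that one.
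\end{rem}

\section{Appendix: proof of Proposition \ref{LY}}
We first compute the derivative, and then estimate its terms of highest order.

\subsection{The derivative}
Keep $S$ fixed and vary $F$ in the direction $u$. Then
\begin{equation}\label{var}
\dot\Gamma_1=\left(-\frac{u_1\circ\Gamma_1}{\partial_x\phi\circ\Gamma_1},\,0\right),\qquad\dot\Gamma_{i+1}=u\circ\Gamma_i+(DF\circ\Gamma_i)\dot\Gamma_i.
\end{equation}
So the variation of (\ref{RS}) has the form $\sum_{i=1}^3m_i\,u\circ\Gamma_i$. Its variation with $S$ has the form $k\,\dot S$. The operators $m_i(p)$ and $k(p)$ are smooth functions of $p$, $S$, the points $\Gamma_j(p)$ and the values of $F$ and $DF$ at these points. The normalization determines $\dot S$, and at every point of $B$ the derivative of $R$ is given by
\begin{equation}\label{DR}
DR_vu=\sum_im_i\,u\circ\Gamma_i-k\,(Nk)^{-1}N\Big(\sum_im_i\,u\circ\Gamma_i\Big).
\end{equation}
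At $v=0$ we have $\Gamma_2=(\lambda x,0)$, $\Gamma_3=(g(\lambda x),0)$ and
\begin{equation}\label{mi}
m_1=0,\qquad m_2=\operatorname{diag}\left(\lambda^{-1}g'(g(\lambda x)),\,2\right),\qquad m_3=\operatorname{diag}(\lambda^{-1},0).
\end{equation}
This gives $DR_0=P\mathcal T$.

For $v$ in a small ball of $X_r$, the functions $m_i$ and $k$ are bounded in $\Cc^1$. The dependence of $\Gamma_i$, $m_i$ and $k$ on $v$ is Lipschitz from the $\Cc^1$ norm to the $\Cc^0$ norm. Also $\|u\circ\Gamma-u\circ\Gamma'\|_0\le\|u\|_1\|\Gamma-\Gamma'\|_0$. Hence
$$L_{v,v'}=\int_0^1DR_{v+t(v'-v)}\,dt,$$
with the integral taken pointwise on $B$, satisfies (\ref{H1}). So $R$ is jump-out differentiable.

\subsection{The terms of highest order}
Let $s\ge1$, $w=1+|g'|^s$ and $G=|g'(g(\lambda x))|$. The fixed point equation gives $|g'(\lambda x)|=|g'(x)|/G$. By (\ref{rough}), $2\le G\le1/\sigma$ and
\begin{equation}\label{weight}
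\begin{aligned}
&\frac1\sigma|\lambda g'(\lambda x)|^s\,w(g(\lambda x))+\frac G\sigma\,\sigma^s\,w(\lambda x)\\
&\qquad=\sigma^{s-1}\left(G+(1+G^{-s}+G^{1-s})|g'(x)|^s\right)\le\sigma^{s-2}w(x).
\end{aligned}
\end{equation}
By (\ref{mi}), the left side is $\sum_i|m_i|\,\|D\Gamma_i\|^s\,w\circ\Gamma_i$ for the first component at $v=0$. For the second component, with weight $1$, the corresponding sum is $2\sigma^s<\sigma^{s-2}$.

Differentiate (\ref{DR}) once. The terms which do not contain $Du$ are $O(\|u\|_0)$. The others are $m_i(Du\circ\Gamma_i)D\Gamma_i$, where $m_i$, $\Gamma_i$ and $D\Gamma_i$ are within $O(\|v\|_1)$ of their values at $v=0$. By (\ref{weight}),
$$[DR_vu]_1\le\left(\sigma^{-1}+O(\|v\|_1)\right)[u]_1+C\|u\|_0.$$
Integration gives the second inequality in (\ref{H2}).

Because $S$ is affine, the second derivatives of the $\Gamma_i$ satisfy the relations (\ref{var}), with $u\circ\Gamma_i$ replaced by $(D^2F\circ\Gamma_i)(D\Gamma_i,D\Gamma_i)$. Therefore
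$$D^2RF=\sum_im_i\,(D^2F\circ\Gamma_i)(D\Gamma_i,D\Gamma_i).$$
Substitute $F=F_*+v$. Since $F_*$ is smooth, its contribution differs from $D^2F_*$ by $O(\|v\|_2)$ in $\Cc^1$. The factors $m_i$ and $D\Gamma_i$ are bounded in $\Cc^1$. Hence, up to an error $O(\|v\|_2|p-q|)$, the difference $D^2Rv(p)-D^2Rv(q)$ equals
$$\sum_im_i(p)\left(D^2v(\Gamma_ip)-D^2v(\Gamma_iq)\right)(D\Gamma_i(p),D\Gamma_i(p)).$$
If $|p-q|\le\nu$, then $|\Gamma_ip-\Gamma_iq|\le(\|D\Gamma_i(p)\|+C\nu)|p-q|$, and (\ref{weight}) applies with $s=r$. The pairs with $|p-q|>\nu$ contribute at most $C_\nu\|v\|_2$ to $[Rv]_r$. We obtain
$$[Rv]_r\le\left(\sigma^{\alpha}+O(\nu^\alpha+\|v\|_1^\alpha)\right)[v]_r+C_\nu\|v\|_2.$$
Choose $\nu$ and the ball small. By interpolation, $C_\nu\|v\|_2$ is at most an arbitrarily small multiple of $[v]_r$ plus $C\|v\|_0$. This is the first inequality in (\ref{H2}). The same computation, with the coefficients (\ref{mi}), gives the inequality for $[Lu]_r$. \qed

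\end{document}
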